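\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\oO}{\overline\Omega}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\title[Allen-Cahn equation with contact angle conditions]{Convergence of the Allen-Cahn equation with Neumann and contact angle conditions on general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Allen-Cahn equation with potential $W$ and boundary energy density $\beta$ on an arbitrary smooth bounded domain, for initial data with values in $[-1,1]$ and bounded energy. If $|\beta'|\le\sqrt{2W}$, which allows every contact angle, we prove that the discrepancy vanishes up to the boundary and that the limit is a Brakke flow whose density is quantized on the boundary as well. For the Neumann condition the limit is an integral free-boundary Brakke flow. The constant $1$ in the condition on $\beta$ is optimal.
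\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the limit as $\e\to0$ of
\begin{equation}\label{AC}
\left\{\begin{array}{ll}
\partial_tu^\e=\Delta u^\e-\e^{-2}W'(u^\e),& t>0,\ x\in\Omega,\\[2pt]
\e\,\partial_\nu u^\e=-\beta'(u^\e),& t>0,\ x\in\pO,\\[2pt]
u^\e(x,0)=u_0^\e(x),& x\in\Omega.
\end{array}\right.
\end{equation}
Here $\Omega\subset\R^n$ is a smooth bounded domain with outer unit normal $\nu$, $W$ is a double-well potential vanishing at $\pm1$, and $\beta$ is the energy per unit area of the wall. The Neumann problem is the case $\beta=0$. Solutions decrease the energy
\[
E^\e[u]:=\int_\Omega\Big(\frac\e2|\nabla u|^2+\frac{W(u)}\e\Big)dx+\int_{\pO}\beta(u)\,d\Ha .
\]
Define the energy density, the discrepancy and the energy measure by
\begin{equation}\label{defmu}
\begin{gathered}
e^\e_t:=\frac\e2|\nabla u^\e|^2+\frac{W(u^\e)}\e,\qquad
\xi^\e_t:=\frac\e2|\nabla u^\e|^2-\frac{W(u^\e)}\e,\\
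\mu^\e_t:=e^\e_t\,dx\lfloor_\Omega+\beta(u^\e)\,\Ha\lfloor_{\pO}.
\end{gathered}
\end{equation}
When the initial energies are bounded, $\mu_t^\e$ should converge to a mean curvature flow that meets $\pO$ at the angle $\vartheta$ given by Young's law $\sigma\cos\vartheta=\beta(1)-\beta(-1)$, where $\sigma=\int_{-1}^1\sqrt{2W}$. The difficulty is that transition layers can collect on $\pO$, as they do in the examples of \cite{MNW,MW}.

Away from the boundary the limit is understood. Ilmanen \cite{Il} proved that it is a mean curvature flow in the sense of Brakke \cite{Br}. Soner \cite{So} allowed general initial data, and Tonegawa \cite{To} localized these results and proved that the density is an integer multiple of $\sigma$.

For $\beta=0$, Mizuno and Tonegawa \cite{MT} obtained a rectifiable Brakke flow up to the boundary when $\Omega$ is strictly convex. Kagaya \cite{Ka} treated non-convex domains for prepared initial data, with bounds on the density ratios, the gradient and the discrepancy. Both papers prove integrality only in the interior, while the theory of free-boundary Brakke flows due to Edelen \cite{Ed} requires it on $\oO$. Li, Parise and Sarnataro \cite{LPS} proved integrality up to the boundary for time-independent solutions.

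Less is known for $\beta\neq0$. Minimizers were studied by Modica \cite{Mo2}, and critical points by Kagaya and Tonegawa \cite{KT2}. The flow converges as long as a smooth limit flow exists \cite{AM,HM}, and it converges to a BV solution if the energies converge \cite{HL}. The work closest to ours is that of Marshall-Stevens, Takada, Tonegawa and Workman \cite{MTTW}. For $|\beta'|\le c\sqrt{2W}$ with $c<1$, they derive a contact angle condition from the \emph{assumption} that the discrepancy does not concentrate on $\pO$. They leave open both this assumption and the convergence to a Brakke flow.

We settle these questions for all smooth bounded domains, all initial data with $|u_0^\e|\le1$ and bounded energy, and all $\beta$ with $|\beta'|\le\sqrt{2W}$. We prove that (1) the discrepancy tends to zero in $L^1(\Omega)$, (2) the limit measure is rectifiable on $\oO$ and has quantized density on $\pO$, and (3) Brakke's inequality holds with no boundary condition on the test functions. If $|\beta'|<\sqrt{2W}$ on $(-1,1)$, we also obtain Young's law and show that, at almost every time, no layer lies on the part of $\pO$ with negative mean curvature. Statements (1) and (2) can fail if $|\beta'|\le c\sqrt{2W}$ with any $c>1$.

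The proof uses no monotonicity formula for \eqref{AC} at the boundary. A trace estimate and unique continuation show that, at scale $\e$, the solution is one-dimensional near most boundary points. A blow-up argument in the manner of Chen \cite{Ch} then removes the positive part of the discrepancy. The negative part disappears because the limit stress tensor must annihilate $\nu$ on $\pO$. For quantization we use a version of Allard's strong constancy lemma \cite{Al2} to pass to individual normal lines. One-dimensional slicing is the classical route to integrality \cite{HT}. Recent forms of it appear in \cite{LPS2}, for stable solutions and following De Rosa and Pigati, and in \cite{Wil}, in the interior.

Section \ref{sec:main} states the results. Sections \ref{sec:bdry} and \ref{sec:above} contain the trace estimate and the upper estimate on the discrepancy. Section \ref{sec:conv} constructs the limit measures, Section \ref{sec:van} proves that the discrepancy vanishes, and Section \ref{sec:dens} computes the boundary density. The main theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:final} discusses their sharpness.

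\section{Preliminaries and main results}\label{sec:main}

\subsection{Basic notation}
Let $\N_0:=\{0,1,2,\dots\}$ and $d:=\dist(\cdot,\pO)$. The gradient and the divergence along $\pO$ are $\nabla^\top$ and $\dv_{\pO}$. We put $H:=\dv_{\pO}\nu$, which is positive for a ball. For a vector field $g$ let $g^\top:=g-(g\cdot\nu)\nu$ on $\pO$. We call $g$ \emph{tangential} if $g\cdot\nu=0$ on $\pO$. For matrices, $A\cdot B:=\sum A_{kl}B_{kl}$. The trace on $\pO$ of $\chi\in BV(\Omega)$ is $\Tr\chi$. Integrals over $\Omega$ and $\pO$ with no measure displayed are with respect to $dx$ and $\Ha$.

\subsection{Varifold}
We follow \cite{Al1,Si}. All varifolds are $(n-1)$-dimensional. A varifold on $\oO$ is regarded as a varifold in $\R^n$, with weight $\|V\|$ and first variation $\delta V(g)=\int S\cdot\nabla g\,dV(x,S)$. A measure $\theta\,\Ha\lfloor_M$ with $M$ countably rectifiable is called rectifiable, and integral if $\theta$ is integer valued. It determines a varifold through the approximate tangent planes of $M$. If $\|\delta V\|$ is finite, the generalized mean curvature vector is $-d(\delta V)/d\|V\|$.

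We use two facts about a varifold $V$ with finite $\|\delta V\|$. First,
\begin{equation}\label{ac}
\|V\|\ll\Ha .
\end{equation}
Indeed, at $\|V\|$ a.e.\ $x$ the ratio $\|\delta V\|(B_r(x))/\|V\|(B_r(x))$ is bounded for small $r$, so the density at $x$ is finite by the monotonicity formula \cite[\S17]{Si}. The second fact is a consequence of Menne's theorem \cite{Me}.

\begin{theorem}[\cite{Me}]\label{menne}
Let $V$ be an integral varifold with finite $\|\delta V\|$, and let $M$ be a $C^2$ hypersurface. Then the generalized mean curvature vector of $V$ equals the mean curvature vector of $M$ at $\|V\|$ a.e.\ point of $M$.
\end{theorem}

\subsection{Setting of the problem}
Let $n\ge2$ and let $\Omega\subset\R^n$ be any bounded domain with smooth boundary. As in \cite{MT}, $W\in C^3(\R)$ is non-negative with $W(\pm1)=0$, and for some $\gamma\in(-1,1)$, $\alpha\in(0,1)$ and $\kappa>0$,
\begin{equation}\label{W}
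W'>0\text{ on }(-1,\gamma),\quad W'<0\text{ on }(\gamma,1),\quad W''(s)\ge\kappa\text{ for }\alpha\le|s|\le1 .
\end{equation}
Put $\Phi(s):=\int_{-1}^s\sqrt{2W}$, so that $\sigma=\Phi(1)$. Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=0$. We assume that $\beta\in C^3([-1,1])$ satisfies
\begin{equation}\label{beta}
\beta\ge0,\qquad|\beta'|\le\sqrt{2W}\quad\text{on }[-1,1].
\end{equation}
The first condition is only a normalization. Up to a constant, $\beta=\cos\vartheta\,\Phi$ satisfies \eqref{beta} for every $\vartheta\in[0,\pi]$. Let $\e_i\to0$, and let $u_0^{\e_i}\in W^{1,2}(\Omega)$ satisfy
\begin{equation}\label{init}
|u_0^{\e_i}|\le1,\qquad E^{\e_i}[u_0^{\e_i}]\le c_1 .
\end{equation}
Constants denoted by $C$ depend only on $\Omega,W,\beta,c_1$ unless stated otherwise.

By standard parabolic theory, \eqref{AC} has a unique solution $u^{\e_i}\in C([0,\infty);W^{1,2}(\Omega))$. It is classical on $\oO\times(0,\infty)$, and $|u^{\e_i}|\le1$ because $\pm1$ are solutions. We drop the indices on $u$ and $\e$ when convenient. For $\phi\in C^1(\oO\times[0,\infty))$, integration by parts gives
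\begin{equation}\label{energy}
\mu_t^\e(\phi)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\mu^\e_t(\partial_t\phi)-\int_\Omega\e\phi\,(\partial_tu)^2-\int_\Omega\e\,\partial_tu\,\nabla u\cdot\nabla\phi\Big)dt,
\end{equation}
since the boundary term cancels the time derivative of the wall energy. In particular,
\begin{equation}\label{diss}
\mu_t^{\e_i}(\oO)\le c_1,\qquad\int_0^\infty\Lambda_i(t)\,dt\le c_1,\quad\text{where }\Lambda_i(t):=\int_\Omega\e_i(\partial_tu^{\e_i})^2 .
\end{equation}
The function $u(\e x,\e^2t)$ is a bounded solution of \eqref{AC} with $\e=1$ on the uniformly smooth domain $\e^{-1}\Omega$. The local H\"older and Schauder estimates \cite{LSU} therefore give a constant $c_2$ with
\begin{equation}\label{C2}
\e|\nabla u|+\e^2|\nabla^2u|\le c_2\quad\text{on }\oO\times[\e^2,\infty).
\end{equation}
From the interior theory we need only the following statement, which involves no boundary condition.

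\begin{theorem}[\cite{To}, building on \cite{Il,So}]\label{interior}
Let $u^{\e_i}$ solve the first equation of \eqref{AC} and satisfy $|u^{\e_i}|\le1$, $\int_\Omega e_t^{\e_i}\le c_1$ and $\int_0^\infty\Lambda_i\,dt\le c_1$. If $e_t^{\e_i}dx$ converges in $\Omega$ for all $t$, then for a.e.\ $t$ the limit is $\sigma$ times an integral measure in $\Omega$.
\end{theorem}

\subsection{Main results}
Assume \eqref{W}--\eqref{init}. The next five theorems refer to one and the same subsequence.

\begin{theorem}\label{T1}
There are a subsequence, Radon measures $\mu_t$ on $\oO$ and functions $\chi_t\in BV(\Omega;\{\pm1\})$ such that $\mu_t^{\e_i}\rightharpoonup\mu_t$ on $\oO$ and $u^{\e_i}(\cdot,t)\to\chi_t$ in $L^1(\Omega)$ for all $t\ge0$. For a.e.\ $t$, the measure $\mu_t$ is rectifiable on $\oO$ and
\[
\lim_{i\to\infty}\int_\Omega|\xi_t^{\e_i}|\,dx=0 .
\]
\end{theorem}

For such $t$, let $V_t$ be the rectifiable varifold with weight $\mu_t$, and write $\mu_t\lfloor_{\pO}=\theta_t\,\Ha\lfloor_{\pO}$. The possible values of $\theta_t$ are described by
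\begin{gather*}
F_+:=\beta+\sigma-\Phi,\qquad F_-:=\beta+\Phi,\\
D:=\{F_+(s):|s|\le1,\ F_+'(s)=0\}\cup\{F_-(s):|s|\le1,\ F_-'(s)=0\}.
\end{gather*}
The set $D$ is compact and contains $F_\pm(\pm1)=\beta(\pm1)$.

\begin{theorem}\label{T2}
For a.e.\ $t$, the measure $\sigma^{-1}\mu_t\lfloor_\Omega$ is integral and $\theta_t\in D+\sigma\N_0$ a.e.\ on $\pO$. In particular, $\sigma^{-1}V_t$ is integral on $\oO$ if $\beta=0$ or $\beta=\Phi$.
\end{theorem}

\begin{theorem}\label{T3}
We have $\int_0^T\|\delta V_t\|(\oO)^2\,dt\le C(1+T)$ for all $T>0$. For a.e.\ $t$ and all tangential $g\in C^1(\oO;\R^n)$,
\[
\delta V_t(g)=-\int_\Omega h\cdot g\,d\mu_t ,
\]
where $h$ is the generalized mean curvature vector of $V_t$ in $\Omega$. Moreover $\int_0^\infty\!\int_\Omega|h|^2\,d\mu_tdt\le c_1$.
\end{theorem}

\begin{theorem}\label{T4}
For every non-negative $\phi\in C^1(\oO\times[0,\infty))$ and all $0\le t_1<t_2<\infty$,
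\begin{equation}\label{brakke}
\mu_t(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(\int_\Omega(-\phi|h|^2+\nabla\phi\cdot h)\,d\mu_t+\int_{\oO}\partial_t\phi\,d\mu_t\Big)dt .
\end{equation}
\end{theorem}

For $\beta=0$ these theorems say that $\sigma^{-1}\mu_t$ is a free-boundary Brakke flow in the sense of \cite{Ed}, and they contain the main theorems of \cite{MT,Ka}. More can be said when
\begin{equation}\label{strict}
|\beta'|<\sqrt{2W}\quad\text{on }(-1,1).
\end{equation}
This covers $\beta=0$ and all $\beta$ considered in \cite{MTTW}.

\begin{theorem}\label{T5}
Assume \eqref{strict}. The following hold for a.e.\ $t$.
\begin{itemize}
\item[(1)] There are $\tilde\chi_t\in BV(\pO;\{\pm1\})$ and $k_t\in L^1(\pO;\N_0)$ such that $u^{\e_i}(\cdot,t)\to\tilde\chi_t$ in $L^1(\pO)$ and
\[
\theta_t=\sigma k_t+\beta(\tilde\chi_t),\qquad\tilde\chi_t=(-1)^{k_t}\Tr\chi_t .
\]
Hence $e_t^{\e_i}dx\rightharpoonup\mu_t\lfloor_\Omega+\sigma k_t\Ha\lfloor_{\pO}$ on $\oO$. The varifold $V_t^{\rm b}$ with this weight is $\sigma$ times an integral varifold.
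\item[(2)] There is a non-negative finite measure $\lambda_t$ on $\pO$ such that, for all $g\in C^1(\oO;\R^n)$,
\[
\delta V^{\rm b}_t(g)+(\beta(1)-\beta(-1))\int_{\{\tilde\chi_t=1\}}\dv_{\pO}g^\top=-\int_\Omega h\cdot g\,d\mu_t+\int_{\pO}g\cdot\nu\,d\lambda_t .
\]
\item[(3)] $k_t=0$ and $\tilde\chi_t=\Tr\chi_t$ a.e.\ on $\{H<0\}$.
\end{itemize}
\end{theorem}

For tangential $g$, statement (2) is the varifold form of Young's law used in \cite{KT1,MTTW}. Finally, the bound in \eqref{beta} cannot be relaxed by any factor.

\begin{theorem}\label{T6}
Let $\Omega$ be the unit disc in $\R^2$ and let $c>1$. There are $\beta\ge0$ with $|\beta'|\le c\sqrt{2W}$ and time-independent solutions $u^{\e_i}$ of \eqref{AC} satisfying \eqref{init} such that $\liminf_i\int_\Omega|\xi^{\e_i}|>0$ and $\mu^{\e_i}\rightharpoonup\theta\,\mathcal H^1\lfloor_{\pO}$, with a constant $\theta\notin D+\sigma\N_0$.
\end{theorem}

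\section{Boundary energy estimate}\label{sec:bdry}

Most of the analysis takes place at a fixed time, in the following setting.

\begin{definition}
A sequence $u_j\in C^2(\oO)$, with parameters $\e_j\to0$, is \emph{admissible} if each $u_j$ satisfies the boundary condition of \eqref{AC}, the bounds \eqref{init} and \eqref{C2}, and
\[
\Lambda:=\sup_j\int_\Omega\frac{f_j^2}{\e_j}<\infty,\qquad f_j:=\e_j\Delta u_j-\frac{W'(u_j)}{\e_j}.
\]
We write $e_j,\xi_j,\mu_j$ for the quantities \eqref{defmu} formed with $u_j$.
\end{definition}

For $t>0$, the functions $u^{\e_i}(\cdot,t)$ form an admissible sequence, for large $i$, along any subsequence on which $\Lambda_i(t)$ is bounded. For $g\in C^1(\oO;\R^n)$ define
\[
\mathcal S_j(g):=\int_\Omega(e_jI-\e_j\nabla u_j\otimes\nabla u_j)\cdot\nabla g+\int_{\pO}\beta(u_j)\dv_{\pO}g,
\]
and on $\pO$ define
\[
p_j:=\frac{\e_j}2|\nabla^\top u_j|^2+\frac{2W(u_j)-\beta'(u_j)^2}{2\e_j}.
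\]
By \eqref{beta}, both terms of $p_j$ are non-negative. Computations like the next one appear in \cite{MT,KT2,MTTW}.

\begin{proposition}\label{stress}
We have
\begin{equation}\label{id}
\mathcal S_j(g)=\int_\Omega f_j\,g\cdot\nabla u_j+\int_{\pO}\big(p_j+H\beta(u_j)\big)\,g\cdot\nu
\end{equation}
and
\begin{equation}\label{trace}
\int_{\pO}p_j\le C\Big(1+\Big(\int_\Omega\frac{f_j^2}{\e_j}\Big)^{1/2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Omit $j$. The divergence of $eI-\e\nabla u\otimes\nabla u$ is $-f\nabla u$. By the boundary condition, the boundary integrand in the divergence theorem is
\[
e\,g\cdot\nu-\e\,\partial_\nu u\;g\cdot\nabla u=p\,g\cdot\nu+g\cdot\nabla^\top\beta(u).
\]
Since $\int_{\pO}\dv_{\pO}(\beta(u)g)=\int_{\pO}H\beta(u)\,g\cdot\nu$, we obtain \eqref{id}. Note that
\begin{equation}\label{CS}
\Big|\int_\Omega f\,g\cdot\nabla u\Big|\le\Big(2c_1\int_\Omega\frac{f^2}\e\Big)^{1/2}\sup|g| .
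\end{equation}
Taking for $g$ a fixed smooth extension of $\nu$ gives \eqref{trace}.
\end{proof}

\section{Estimate on the discrepancy from above}\label{sec:above}

\begin{proposition}\label{above}
For every admissible sequence, $\int_\Omega(\xi_j)^+\to0$.
\end{proposition}

We first treat the region near the wells and the region near the wall.

\begin{lemma}\label{wells}
For $0<\tau\le(1-\alpha)/2$, we have $\limsup_j\int_{\{|u_j|\ge1-\tau\}}e_j\le C\tau$.
\end{lemma}

\begin{proof}
Let $\zeta(s)=s-\operatorname{sign}s$ for $1-\tau\le|s|\le1$, and let $\zeta$ be linear on $[-1+\tau,1-\tau]$. Then $|\zeta|\le\tau$, and
\[
\int_\Omega\Big(\e\zeta'(u)|\nabla u|^2+\frac{W'(u)\zeta(u)}\e\Big)=-\int_\Omega f\zeta(u)-\int_{\pO}\beta'(u)\zeta(u)\le C\tau\big(1+\sqrt{\e\Lambda}\big).
\]
For $|s|>1-\tau$ we have $\zeta'=1$ and $W'\zeta\ge\kappa\zeta^2\ge W/C$. For $|s|<1-\tau$ we have $\zeta'\ge-2\tau$. In that range $W'\zeta\ge0$ if $|s|\ge\alpha$, and $W'\zeta\ge-C\tau W$ if $|s|\le\alpha$. The claim follows from the energy bound.
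\end{proof}

\begin{lemma}\label{wall}
For every $R>0$, we have $\int_{\{d<R\e_j\}}|\xi_j|\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. Let $R_j:=\e_j^{-1/n}$, and for $y\in\pO$ set
\[
a_j(y):=\e_j^{2-n}\Big(\int_{\pO\cap B_{R_j\e_j}(y)}p_j+\int_{\Omega\cap B_{R_j\e_j}(y)}f_j^2\Big).
\]
By Fubini's theorem and \eqref{trace}, $\int_{\pO}a_j\le C(1+\Lambda)R_j^{n-1}\e_j\to0$. Pass to a subsequence with $a_j\to0$ a.e.

Fix $y$ with $a_j(y)\to0$, and rotate so that $\nu(y)$ points along the negative $z_n$-axis. By \eqref{C2}, any subsequence of $U_j(z):=u_j(y+\e_jz)$ has a further subsequence that converges in $C^1_{\rm loc}$, up to the boundary, to some $U\in C^{1,1}(\{z_n\ge0\})$. Since $a_j(y)\to0$ and $R_j\to\infty$, we have $\Delta U=W'(U)$, and on $\{z_n=0\}$
\[
\nabla^\top U=0,\qquad2W(U)=\beta'(U)^2,\qquad\partial_nU=\beta'(U).
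\]
Thus $U$ equals a constant $s_0$ on $\{z_n=0\}$.

Let $Q$ solve $Q''=W'(Q)$ with $Q(0)=s_0$ and $Q'(0)=\beta'(s_0)$. Then $(Q')^2=2W(Q)$, so $Q$ is $\pm1$ or a translate of $q(\pm\,\cdot)$. The function $w:=U-Q(z_n)$ has zero Cauchy data on $\{z_n=0\}$. Its extension by zero belongs to $C^{1,1}(\R^n)$ and satisfies $|\Delta w|\le C|w|$. Unique continuation \cite{Ar} gives $w=0$, and hence $|\nabla U|^2=2W(U)$.

We have shown that $\e_j\xi_j(y-\e_js\nu(y))\to0$ for a.e.\ $y\in\pO$ and all $s\ge0$. These functions are uniformly bounded by \eqref{C2}, so
\[
\int_{\{d<R\e_j\}}|\xi_j|\le C\int_{\pO}\int_0^R\e_j|\xi_j(y-\e_js\nu(y))|\,ds\,d\Ha(y)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{above}]
By Modica's inequality \cite{Mo1}, every entire solution of $\Delta U=W'(U)$ with $|U|\le1$ satisfies $|\nabla U|^2\le2W(U)$. By compactness, for each $\eta>0$ there is therefore an $R$ with the following property. If $|U|\le1$ and $|\nabla U|+|\nabla^2U|\le c_2$ on $B_R$, and if $\int_{B_R}(\Delta U-W'(U))^2\le1/R$, then $\frac12|\nabla U(0)|^2-W(U(0))\le\eta$.

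Consequently $\xi_j\le\eta/\e_j$ on $\{d\ge R\e_j\}\setminus Z_j$, where
\[
Z_j:=\Big\{x\in\Omega:\ d(x)\ge R\e_j,\ \e_j^{2-n}\int_{B_{R\e_j}(x)}f_j^2>\frac1R\Big\}.
\]
The volume of $Z_j$ is at most $CR^{n+1}\Lambda\e_j^3$, and $|\xi_j|\le C/\e_j$. Hence $\int_{Z_j}|\xi_j|\to0$. With $m_\tau:=\min_{|s|\le1-\tau}W(s)>0$, we have $\eta/\e_j\le\eta e_j/m_\tau$ on $\{|u_j|\le1-\tau\}$. Lemmas \ref{wells} and \ref{wall} now give
\[
\limsup_j\int_\Omega(\xi_j)^+\le C\tau+\frac{c_1\eta}{m_\tau}.
\]
Let $\eta\to0$ and then $\tau\to0$.
\end{proof}

\section{Convergence of the energy measures}\label{sec:conv}

\begin{proposition}\label{conv}
Along a subsequence, $\mu_t^{\e_i}\rightharpoonup\mu_t$ on $\oO$ and $u^{\e_i}(\cdot,t)\to\chi_t$ in $L^1(\Omega)$ for every $t\ge0$. Here $\chi_t\in BV(\Omega;\{\pm1\})$ is continuous in $t$ with values in $L^1(\Omega)$, and $\frac\sigma2|D\chi_t|\le\mu_t$.
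\end{proposition}

\begin{proof}
Let $\phi\in C^1(\oO)$. By \eqref{energy} and \eqref{diss}, the variation of $t\mapsto\mu_t^{\e_i}(\phi)$ on $[0,T]$ is at most $c_1(\sup|\phi|+\sqrt{2T}\sup|\nabla\phi|)$. Helly's theorem and a diagonal argument over a countable dense set of $\phi$ give the convergence of the measures. Next, $|\nabla\Phi(u)|\le e^\e_t$ and
\[
\int_\Omega|\Phi(u(\cdot,t_2))-\Phi(u(\cdot,t_1))|\le\int_{t_1}^{t_2}\!\!\int_\Omega\sqrt{2W(u)}\,|\partial_tu|\,dt\le c_1\sqrt{2(t_2-t_1)} .
\]
The remaining claims follow from compactness in $BV$, the Arzel\`a-Ascoli theorem, and $\int_\Omega W(u)\le c_1\e$.
\end{proof}

The next lemma turns statements about admissible sequences into statements along a subsequence that does not depend on $t$.

\begin{lemma}\label{select}
Let $X_i$ be uniformly bounded continuous maps from $(0,\infty)$ to a Banach space. Suppose that for a.e.\ $t$ there is an $X(t)$ such that $X_i(t)\to X(t)$ along every subsequence on which $\Lambda_i(t)$ is bounded. Then, along one subsequence, $X_i(t)\to X(t)$ for a.e.\ $t$.
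\end{lemma}

\begin{proof}
Let $i,i'\to\infty$ along any two sequences, and fix $M>0$. The product of $\|X_i-X_{i'}\|$ and the indicator function of $\{\Lambda_i+\Lambda_{i'}\le M\}$ tends to zero a.e. By \eqref{diss}, the complement of this set has measure at most $2c_1/M$. Hence $X_i$ is a Cauchy sequence in $L^1(0,T)$ for each $T$, and a subsequence converges a.e. Along this subsequence Fatou's lemma gives $\liminf\Lambda_i(t)<\infty$ for a.e.\ $t$, which identifies the limit as $X(t)$.
\end{proof}

\section{Vanishing of the discrepancy}\label{sec:van}

In this section and the next, $u_j$ is an admissible sequence such that $\mu_j\rightharpoonup\mu$ on $\oO$, $u_j\to\chi\in BV(\Omega;\{\pm1\})$ in $L^1(\Omega)$, and $\mu\lfloor_\Omega$ is rectifiable. In $\Omega$ let $\nn$ be a unit normal to the approximate tangent plane of $\mu$, and on $\pO$ let $\nn:=\nu$. Define the varifold $V$ by $V(\phi):=\int\phi(x,I-\nn\otimes\nn)\,d\mu$.

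\begin{proposition}\label{vanish}
The following hold.
\begin{itemize}
\item[(1)] $\int_\Omega|\xi_j|\to0$.
\item[(2)] $\int_\Omega\e_j(g\cdot\nabla u_j)^2\to\int_\Omega(g\cdot\nn)^2\,d\mu$ for every tangential $g\in C(\oO;\R^n)$.
\item[(3)] $\mathcal S_j(g)\to\delta V(g)$ for every $g\in C^1(\oO;\R^n)$.
\item[(4)] $\mu\lfloor_{\pO}=\theta\,\Ha\lfloor_{\pO}$ for some $\theta\in L^1(\pO)$. Thus $V$ is the rectifiable varifold with weight $\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
The limits in (1)--(3) do not depend on the subsequence, so we may pass to subsequences. Assume that, on $\oO$,
\[
e_j\,dx\rightharpoonup\mu',\qquad\e_j\nabla u_j\otimes\nabla u_j\,dx\rightharpoonup A\mu',
\]
and that $\beta(u_j)$ converges weakly-$*$ in $L^\infty(\pO)$ to $b$. Then $\mu=\mu'+b\,\Ha\lfloor_{\pO}$, and $A$ is a bounded, symmetric, non-negative matrix field. Since $\xi_j=\e_j|\nabla u_j|^2-e_j$, we have $\xi_j\,dx\rightharpoonup(\operatorname{tr}A-1)\mu'$. Proposition \ref{above} gives $\operatorname{tr}A\le1$ $\mu'$ a.e.

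If $g=0$ on $\pO$, then \eqref{id} and \eqref{CS} yield
\begin{equation}\label{limstress}
\Big|\int_{\oO}(I-A)\cdot\nabla g\,d\mu'\Big|\le\sqrt{2c_1\Lambda}\,\sup|g| .
\end{equation}
Let $M$ be either $\pO$ or a $C^1$ hypersurface in $\Omega$. In a small open set write $M=\{\rho=0\}$, with $\rho\in C^1$ and $\nabla\rho\ne0$. Take a $C^1$ vector field $Y$ with compact support in that set, and a function
\begin{equation}\label{zeta}
\zeta\in C_c^1(\R),\qquad\zeta(0)=0,\qquad\zeta'(0)=1 .
\end{equation}
The field $g_\delta:=\delta\zeta(\rho/\delta)Y$ vanishes on $\pO$ and tends to zero uniformly as $\delta\to0$. Its gradient stays bounded and converges pointwise, to $Y\otimes\nabla\rho$ on $M$ and to $0$ elsewhere. By \eqref{limstress}, $(I-A)\nabla\rho=0$ $\mu'$ a.e.\ on $M$.

Countably many such $M$ carry $\mu'$, so $A\nn=\nn$ $\mu'$ a.e. A symmetric non-negative matrix with this property and with trace at most $1$ must equal $\nn\otimes\nn$. Hence $A=\nn\otimes\nn$, which proves (2) and (3). It also gives $\int_\Omega\xi_j\to0$, and (1) follows from $|\xi_j|=2(\xi_j)^+-\xi_j$. Finally, (3) and Proposition \ref{stress} show that $\|\delta V\|$ is finite. Thus (4) follows from \eqref{ac}.
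\end{proof}

\section{Density on the boundary}\label{sec:dens}

\begin{proposition}\label{density}
We have $\theta\in D+\sigma\N_0$ a.e.\ on $\pO$. If \eqref{strict} holds, then $u_j$ converges in $L^1(\pO)$ to some $\tilde\chi\in BV(\pO;\{\pm1\})$, and
\begin{equation}\label{parity}
\theta=\sigma k+\beta(\tilde\chi),\qquad\tilde\chi=(-1)^k\Tr\chi
\end{equation}
for a function $k:\pO\to\N_0$. The pair $(k,\tilde\chi)$ is determined by $\mu$ and $\chi$.
\end{proposition}

Near $\pO$ we use the coordinates $x=y-s\nu(y)$, where $y\in\pO$ and $s=d(x)$. Their Jacobian is $J(y,s)=1+O(s)$. Put $\nabla'u:=\nabla u-(\nabla u\cdot\nabla d)\nabla d$ and
\[
\omega(\delta):=\mu(\{0<d\le4\delta\}),
\]
which tends to zero with $\delta$. Fix a smooth $\psi:\R\to[0,1]$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Apply Proposition \ref{vanish}(2) to the columns of $\psi(d/2\delta)(I-\nabla d\otimes\nabla d)$. For small $\delta$ this gives the first of the inequalities
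\begin{equation}\label{tilt}
\limsup_j\int_{\{d\le2\delta\}}\e_j|\nabla'u_j|^2\le\omega(\delta),\qquad\limsup_j\int_{\{\delta\le d\le2\delta\}}e_j\le\omega(\delta).
\end{equation}
The second follows from $\mu_j\rightharpoonup\mu$. Define the energy on the normal line through $y$ by
\[
\theta_{j,\delta}(y):=\beta(u_j(y))+\int_0^{2\delta}\psi(s/\delta)\,e_j(y-s\nu(y))\,J(y,s)\,ds .
\]
The main step is that these line energies converge in measure, and not only weakly.

\begin{lemma}\label{lines}
For every $a>0$, $\lim_{\delta\to0}\limsup_j\Ha(\{|\theta_{j,\delta}-\theta|>a\})=0$.
\end{lemma}

\begin{proof}
Let $z=(z_1,\dots,z_{n-1})$ be a chart of $\pO$, and let $\eta\ge0$ be a smooth function with compact support in the chart. Extend both to be constant along normal lines, and put $\eta_\delta:=\eta\,\psi(d/\delta)$. Let $E_k:=\partial/\partial z_k$ in the coordinates $(z,d)$. Both $E_k$ and $\nabla z_l$ are orthogonal to $\nabla d$. Let $m_j$ and $X_j^{kl}$ be the densities on $\R^{n-1}$ of the images under $z$ of
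\[
\eta_\delta\,\mu_j\qquad\text{and}\qquad\eta_\delta\,\e_j(E_k\cdot\nabla u_j)(\nabla z_l\cdot\nabla u_j)\,dx .
\]
By \eqref{tilt}, $\limsup_j\|X_j\|_{L^1}\le C\omega(\delta)$. In this proof $C$ may also depend on the chart and on $\eta$.

For $\varphi\in C_c^1(\R^{n-1})$, insert the tangential field $g=\varphi(z)\eta_\delta E_k$ in \eqref{id}. The terms that contain no derivative of $\varphi$ are bounded by $K\sup|\varphi|$, where $K$ depends on $\delta$ and $\Lambda$ but not on $j$. Therefore
\[
\Big|\int_{\R^{n-1}}\Big(m_j\,\partial_k\varphi-\sum_lX_j^{kl}\partial_l\varphi\Big)dz\Big|\le K\sup|\varphi| .
\]
That is, $\nabla m_j=\dv X_j+b_j$, where $b_j$ is a measure of mass at most $nK$.

The measures $m_j\,dz$ converge weakly to $m\,dz+\varrho$. Here $m\,dz$ is the image of $\eta\theta\,\Ha\lfloor_{\pO}$, and $\varrho$ has mass at most $C\omega(\delta)$. With the heat kernel $G_r$ of Lemma \ref{constancy}, write
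\[
m_j-m=(m_j-G_r*m_j)+G_r*(m_j-m-\varrho)+G_r*\varrho+(G_r*m-m).
\]
Lemma \ref{constancy} estimates the first term. The second tends to zero uniformly as $j\to\infty$. The third has $L^1$ norm at most $C\omega(\delta)$, and the fourth tends to zero in $L^1$ as $r\to0$. Letting $j\to\infty$ and then $r\to0$, we get
\[
\limsup_j\mathcal L^{n-1}(\{|m_j-m|>a\})\le C\omega(\delta)/a .
\]
Now $m_j-m$ equals $\eta\,(\theta_{j,\delta}-\theta)$ times the area element of the chart. Finitely many of the sets $\{\eta=1\}$ cover $\pO$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
\emph{Step 1: choice of lines.} Choose $\delta_j\to0$ so slowly that the following hold: $\theta_{j,\delta_j}\to\theta$ in measure, the two integrals in \eqref{tilt} with $\delta=\delta_j$ tend to zero, and $\delta_j^{-1}(\e_j+\|u_j-\chi\|_{L^1(\Omega)})\to0$. The trace of a $BV$ function satisfies
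\[
\frac1\delta\int_\delta^{2\delta}\!\!\int_{\pO}|\chi(y-s\nu(y))-\Tr\chi(y)|\,d\Ha(y)\,ds\to0\quad\text{as }\delta\to0 .
\]
So there are $s_j\in[\delta_j,2\delta_j]$ with $u_j(y-s_j\nu(y))\to\Tr\chi(y)$ in $L^1(\pO)$. Put
\[
L_j:=s_j/\e_j\to\infty,\qquad w_j(s):=u_j(y-\e_js\nu(y))\quad(0\le s\le L_j).
\]
Then $w_j'(0)=\beta'(w_j(0))$. By the choices above and Proposition \ref{vanish}(1), there is a subsequence along which, for a.e.\ $y\in\pO$,
\begin{gather}
\beta(w_j(0))+\int_0^{L_j}\Big(\frac{(w_j')^2}2+W(w_j)\Big)ds\to\theta(y),\label{l1}\\
\int_0^{L_j}\Big|\frac{(w_j')^2}2-W(w_j)\Big|\,ds\to0,\qquad w_j(L_j)\to\Tr\chi(y)\in\{\pm1\}.\label{l2}
\end{gather}
Define
\[
R_\tau(y):=\liminf_j\int_{\{|w_j|\ge1-\tau\}}\Big(\frac{(w_j')^2}2+W(w_j)\Big)ds .
\]
Lemma \ref{wells} and Fatou's lemma give $\int_{\pO}R_\tau\le C\tau$. Since $R_\tau$ is monotone in $\tau$, we have $R_\tau(y)\to0$ as $\tau\to0$ for a.e.\ $y$. Fix a point $y$ at which all of this holds.

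\emph{Step 2: counting layers.} Fix a small $\tau$. Pass to a subsequence that realizes $R_\tau(y)$ and for which $w_j(0)\to s_0$. By \eqref{C2}, the functions $\frac12(w_j')^2-W(w_j)$ are uniformly Lipschitz. By \eqref{l2} they therefore tend to zero uniformly. Hence $\beta'(s_0)^2=2W(s_0)$, and for large $j$ we have $w_j'\neq0$ wherever $|w_j|\le1-\tau$. Also $|w_j(L_j)|>1-\tau$ for large $j$.

It follows that $\{|w_j|<1-\tau\}$ is a finite union of intervals, on each of which $w_j$ is monotone. On each of them $w_j$ runs through all of $(-1+\tau,1-\tau)$, except on an initial interval containing $s=0$, if there is one. Since
\[
0\le\frac{(w')^2}2+W(w)-|w'|\sqrt{2W(w)}\le\Big|\frac{(w')^2}2-W(w)\Big|,
\]
the energy on these intervals is $\int|(\Phi\circ w_j)'|\,ds+o(1)$. Each complete passage contributes $\sigma_\tau:=\Phi(1-\tau)-\Phi(-1+\tau)$. By \eqref{l1} the number of complete passages is bounded, and we may assume that it is a constant $k$. Along a further subsequence, one of two cases holds for all $j$.

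If $|w_j(0)|\ge1-\tau$, there is no initial interval. Then $|s_0|\ge1-\tau$ and
\begin{equation}\label{caseA}
\theta(y)=\beta(s_0)+k\sigma_\tau+R_\tau(y).
\end{equation}
If $|w_j(0)|<1-\tau$, then $\beta'(s_0)=\pm\sqrt{2W(s_0)}\ne0$, which means $F_\pm'(s_0)=0$. On the initial interval $w_j$ runs from $w_j(0)$ to $\pm(1-\tau)$, with the same sign. Thus
\[
\theta(y)=F_\pm(s_0)+O(\tau)+k\sigma_\tau+R_\tau(y).
\]
In both cases $\dist(\theta(y),D+\sigma\N_0)\le R_\tau(y)+C(1+\theta(y))\tau$. Letting $\tau\to0$ proves the first claim.

\emph{Step 3: the case \eqref{strict}.} The function $\Psi(s):=\int_{-1}^s\sqrt{2W-(\beta')^2}$ is strictly increasing. On $\pO$ we have
\[
|\nabla^\top\Psi(u_j)|\le p_j,\qquad\Psi'(u_j)^2\le2\e_jp_j .
\]
By \eqref{trace} and compactness in $BV$, every subsequence has a further subsequence that converges a.e.\ on $\pO$ to some $\tilde\chi\in BV(\pO;\{\pm1\})$.

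Apply Steps 1 and 2 to such a subsequence. Now $s_0=\tilde\chi(y)$, so \eqref{caseA} holds. Each complete passage changes the sign of $w_j$, so $(-1)^k\tilde\chi(y)=\Tr\chi(y)$. The integer $k$ stays bounded as $\tau\to0$, and \eqref{parity} follows.

Suppose that $(k,\tilde\chi)$ and $(k',\tilde\chi')$ both satisfy \eqref{parity}. Then $\sigma|k-k'|\le|\beta(1)-\beta(-1)|<\sigma$. Hence $k=k'$ and $\tilde\chi=\tilde\chi'$. The limit therefore does not depend on the subsequence, and the whole sequence converges in $L^1(\pO)$.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and \ref{T5}(1)]
Start from the subsequence of Proposition \ref{conv}. By Theorem \ref{interior} and Fatou's lemma, for a.e.\ $t$ the measure $\sigma^{-1}\mu_t\lfloor_\Omega$ is integral and $\liminf_i\Lambda_i(t)<\infty$. For such $t$, Propositions \ref{vanish} and \ref{density} apply to every subsequence on which $\Lambda_i(t)$ is bounded. This gives the rectifiability of $\mu_t$ and the statements about $\theta_t$.

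The limits in these propositions depend only on $\mu_t$ and $\chi_t$. We apply Lemma \ref{select} and a diagonal argument, using countable dense sets of vector fields $g$. We obtain one subsequence along which, for a.e.\ $t$, statements (1)--(3) of Proposition \ref{vanish} hold for $u^{\e_i}(\cdot,t)$. Under \eqref{strict}, Lemma \ref{select} also gives $u^{\e_i}(\cdot,t)\to\tilde\chi_t$ in $L^1(\pO)$ for a.e.\ $t$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T3} and \ref{T4}]
On $\oO\times(t_1,t_2)$, the vector measures $-\e_i\partial_tu^{\e_i}\nabla u^{\e_i}\,dxdt$ have mass at most $c_1\sqrt{2(t_2-t_1)}$. So they converge along a subsequence, and they do not concentrate on time slices. Recall that $\e|\nabla u|^2=e_t^\e+\xi_t^\e$ and that $\xi^{\e_i}\to0$ in $L^1(\Omega\times(0,T))$. By the Cauchy-Schwarz inequality and duality, the limit has the form $v\,d\mu_tdt$, where
\begin{equation}\label{lsc}
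\int_{t_1}^{t_2}\!\!\int_{\oO}\phi|v|^2\,d\mu_tdt\le\liminf_i\int_{t_1}^{t_2}\!\!\int_\Omega\e_i\phi\,(\partial_tu^{\e_i})^2\,dxdt
\end{equation}
for every continuous $\phi\ge0$.

We claim that $v=0$ a.e.\ on $\pO\times(0,\infty)$. Let $g\in C(\oO;\R^n)$ be tangential. The Cauchy-Schwarz inequality and Proposition \ref{vanish}(2) give
\[
\Big|\int_{t_1}^{t_2}\!\!\int_{\oO}v\cdot g\,d\mu_tdt\Big|^2\le c_1\int_{t_1}^{t_2}\!\!\int_\Omega|g|^2\,d\mu_tdt .
\]
Replace $g$ by $\psi(d/\delta)g$ and let $\delta\to0$. The right-hand side tends to zero, so $v^\top=0$ on $\pO$. Next, \eqref{energy} and \eqref{diss} imply
\[
\Big|\int_0^\infty\!\!\int_{\oO}(\partial_t\phi+v\cdot\nabla\phi)\,d\mu_tdt\Big|\le c_1\sup|\phi|\qquad\text{for }\phi\in C_c^1(\oO\times(0,\infty)).
\]
Take $\phi=\delta\zeta(d/\delta)\varphi$, with $\zeta$ as in \eqref{zeta} and $\varphi\in C_c^1(\oO\times(0,\infty))$, and let $\delta\to0$. We obtain $\int_0^\infty\!\int_{\pO}\varphi\,v\cdot\nu\,d\mu_tdt=0$. This proves the claim.

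Let $p_i(\cdot,t)$ be the function of Section \ref{sec:bdry} formed with $u^{\e_i}(\cdot,t)$. By \eqref{trace} and \eqref{diss}, $\int_0^T(\int_{\pO}p_i)^2dt\le C(1+T)$. Along a subsequence, therefore, $p_i\,d\Ha dt\rightharpoonup d\lambda_tdt$, where $\lambda_t\ge0$ and $\int_0^T\lambda_t(\pO)^2dt\le C(1+T)$. We may also assume that $\beta(u^{\e_i})$ converges weakly-$*$ in $L^\infty(\pO\times(0,\infty))$ to $b_t$.

Multiply \eqref{id}, in which $f=\e\,\partial_tu$, by a test function of $t$. Integrate in $t$ and pass to the limit with Proposition \ref{vanish}(3). For a.e.\ $t$ and all $g\in C^1(\oO;\R^n)$ we find
\begin{equation}\label{fv}
\delta V_t(g)=-\int_\Omega v\cdot g\,d\mu_t+\int_{\pO}g\cdot\nu\,d\lambda_t+\int_{\pO}Hb_t\,g\cdot\nu\,d\Ha .
\end{equation}
Thus $v=h$ in $\Omega$, and Theorem \ref{T3} follows from \eqref{fv}, \eqref{lsc} and \eqref{diss}. Passing to the limit in \eqref{energy} with \eqref{lsc} gives \eqref{brakke}.
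\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}(2) and (3)]
By part (1), $b_t=\beta(\tilde\chi_t)$ and
\[
\delta V_t(g)=\delta V_t^{\rm b}(g)+\int_{\pO}\beta(\tilde\chi_t)\big(\dv_{\pO}g^\top+H\,g\cdot\nu\big).
\]
Substituting this in \eqref{fv} and using $\int_{\pO}\dv_{\pO}g^\top=0$ gives (2).

Since $\tilde\chi_t\in BV(\pO)$, the second term on the left of (2) is given by a measure carried by a set of finite $\mathcal H^{n-2}$ measure. Hence $\|\delta V_t^{\rm b}\|$ is finite, and on $\pO$ the generalized mean curvature vector of $V_t^{\rm b}$ is $-(d\lambda_t/d\|V_t^{\rm b}\|)\,\nu$. The mean curvature vector of $\pO$ is $-H\nu$. Theorem \ref{menne}, applied to $\sigma^{-1}V_t^{\rm b}$, shows that
\[
H=\frac{d\lambda_t}{d\|V_t^{\rm b}\|}\ge0\quad\text{a.e.\ on }\{k_t\ge1\}.
\]
This proves (3).
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{The bound on $\beta'$}
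When \eqref{beta} fails, the wall can support a pattern that oscillates at scale $\e$. We construct one by a mountain pass argument.

\begin{proof}[Proof of Theorem \ref{T6}]
Let $\beta'=\rho\sqrt{2W}$, where $\rho\in C_c^\infty((-1,1))$ and $-1<\rho\le c$. Then $F_\pm'=(\rho\mp1)\sqrt{2W}$. Choose $\rho$ so that $\rho-1$ has exactly four zeros $s_1<s_*<s_2<s_3$, changes sign at each of them, and gives $F_+(s_1)=F_+(s_2)=:m$. By taking $s_3$ very close to $1$, we arrange that $F_+>m$ at all other points of $[-1,1]$. By taking $s_1$ close to $1$ and $\rho=-1/2$ on most of $(-1,s_1)$, we arrange that $\min F_-=\beta(-1)>m$. Add a constant to make $\beta\ge0$. The set $D$ is finite with minimum $m$. So for some $\eta>0$ the interval $(m,m+\eta]$ does not meet $D+\sigma\N_0$.

Outside $[-1,1]$, extend $\beta$ by constants and $W$ by its quadratic Taylor polynomials at $\pm1$. Let $\e_k:=2\pi/(kL)$, with $L$ to be chosen. Let $X_k\subset W^{1,2}(\Omega)$ be the space of functions invariant under the rotation by $2\pi/k$. We use polar coordinates $(r,\vartheta)$.

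\emph{A path of small energy.} Let $q(a_l)=s_l$ for $l=1,2$. For $0\le\tau\le1$ define
\[
A_\tau(z):=\min\big\{a_2,\max\{a_1,\ a_1+\tau(L/2+a_2-a_1)-\dist(z,L\mathbb Z)\}\big\}.
\]
Then $A_0=a_1$ and $A_1=a_2$. Each $A_\tau$ is $1$-Lipschitz, and it takes values in $\{a_1,a_2\}$ outside a set of length at most $2(a_2-a_1)$ per period. Consider the path in $X_k$ given by
\[
\tau\mapsto q\Big(\frac{1-r}{\e_k}+\psi(4(1-r))\,A_\tau(\vartheta/\e_k)\Big).
\]
As $k\to\infty$ its energy is at most
\[
\frac{2\pi}L\int_0^L\Big(F_+(q(A_\tau))+\frac\sigma2(A_\tau')^2\Big)dz+o(1)\le2\pi\Big(m+\frac CL\Big)+o(1),
\]
uniformly in $\tau$. At the two ends the energy is at most $2\pi m+o(1)$. Fix $L$ with $C/L<\eta$.

\emph{An energy barrier.} Truncation to $[-1,1]$ does not increase the energy. Every path in $X_k$ with the same ends contains a function whose truncation has mean value $s_*$ on $\pO$. We claim that, for some $\eta'>0$ and all large $k$, such functions have energy at least $2\pi(m+\eta')$.

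Otherwise there are $u_k\in X_k$, along a subsequence, with $|u_k|\le1$, boundary mean $s_*$ and $\limsup E^{\e_k}[u_k]\le2\pi m$. A further subsequence converges in $L^1$ to a radial function in $BV(\Omega;\{\pm1\})$. This function equals a constant $\pm1$ near $\pO$. Integrate the inequality $\frac\e2(\partial_ru)^2+W(u)/\e\ge|\partial_r\Phi(u)|$ along rays, from a circle close to $\pO$, and let the circle approach $\pO$. This gives
\[
E^{\e_k}[u_k]\ge\int_{\pO}F_\pm(u_k)+\int_\Omega\frac{\e_k}{2r^2}(\partial_\vartheta u_k)^2-o(1).
\]
So the sign is $+$, the first integral tends to $2\pi m$, and the second tends to $0$. Let $U_k(z,s)$ be the value of $u_k$ at $r=1-\e_ks$, $\vartheta=\e_kz$. These functions are bounded in $W^{1,2}((0,L)\times(0,1))$, and $\partial_zU_k\to0$ in $L^2$. Their traces on $\{s=0\}$ therefore converge in $L^2$ to a constant, which must be $s_*$. This contradicts $F_+(s_*)>m$.

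\emph{Conclusion.} The functional $E^{\e_k}$ is coercive on $X_k$ with compact lower order terms, so it satisfies the Palais-Smale condition. The mountain pass theorem gives a critical point $u^{\e_k}\in X_k$ with energy between $2\pi(m+\eta')$ and $2\pi(m+\eta)$. By symmetry it is a critical point in $W^{1,2}(\Omega)$. Testing the equation with $(u-1)^+$ and $(u+1)^-$ gives $|u^{\e_k}|\le1$.

Along a subsequence $\mu^{\e_k}\rightharpoonup\mu$, and $\mu$ is rotation invariant. By \cite{HT}, $\sigma^{-1}\mu\lfloor_\Omega$ is the weight of a stationary integral varifold in $\Omega$. By invariance it is carried by countably many concentric circles. Testing stationarity with $\varphi(|x|)x$ shows that it is zero. Hence $\mu=\theta\,\mathcal H^1\lfloor_{\pO}$ with $m+\eta'\le\theta\le m+\eta$, and so $\theta\notin D+\sigma\N_0$.

The proofs of Proposition \ref{vanish}(2) and of the first claim of Proposition \ref{density} use the inequality $|\beta'|\le\sqrt{2W}$ only through $\beta'(\pm1)=0$, Proposition \ref{above} and Proposition \ref{vanish}(4). The first and the last of these hold here. If $\int_\Omega|\xi^{\e_k}|$ tended to zero along a subsequence, we would therefore obtain $\theta\in D+\sigma\N_0$. This is false, so $\liminf_k\int_\Omega|\xi^{\e_k}|>0$.
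\end{proof}

\subsection{Concentration on the boundary}
Let $\beta=0$. Theorem \ref{T5}(3) states that $\mu_t(\{H<0\})=0$ for a.e.\ $t$. There is no such statement on $\{H>0\}$, since in a ball every multiplicity occurs for the time-independent solutions of \cite{MNW}.

Nor can ``a.e.\ $t$'' be replaced by ``every $t>0$'', even if $\mu_0(\pO)=0$. Let $\Omega=B_2\setminus\overline B_1$ and $t_0:=1/(2(n-1))$. For $\sqrt2<a<2$ take $u_0^\e=q((|x|-a)/\e)$. The limit is rotation invariant, so for a.e.\ $t$ it is carried by concentric spheres. Let $\phi=\varphi(|x|^2+2(n-1)t)$, where $\varphi\ge0$ is smooth, vanishes only at $a^2$, and is constant outside a small neighborhood of $a^2$. For $t\le t_0$, Theorem \ref{T3} gives $\int_\Omega\nabla\phi\cdot h\,d\mu_t=-\mu_t(\partial_t\phi)$. Then \eqref{brakke} gives $\mu_t(\phi)\le\mu_0(\phi)=0$. Thus $\mu_t$ is supported on the sphere of radius $(a^2-2(n-1)t)^{1/2}$. By Proposition \ref{conv}, $\chi_t$ has opposite signs on the two sides of this sphere, so the density of $\mu_t$ is at least $\sigma$. Letting $a\downarrow\sqrt2$ along a diagonal sequence yields a limit with $\mu_0(\pO)=0$ and $\mu_{t_0}(\partial B_1)>0$.

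Mizuno and Tonegawa \cite[Section 8]{MT} asked whether, in a strictly convex domain, $\mu_0(\pO)=0$ implies $\mu_t(\pO)=0$ for all $t>0$. The example above shows that this fails for general domains. We have not settled the strictly convex case.

\section{Appendix}

The following is a quantitative form of Allard's strong constancy lemma \cite{Al2}. The use of singular integrals follows \cite{DDG}. Let $G_r$ be the heat kernel on $\R^N$ at time $r^2$.

\begin{lemma}\label{constancy}
Let $m$ and $X=(X^{kl})$ be bounded functions with compact support in $\R^N$. Suppose that $\nabla m=\dv X+b$ for a finite vector measure $b$. Then, for all $a,r>0$,
\[
\mathcal L^N(\{|m-G_r*m|>a\})\le\frac{C(N)}a\big(\|X\|_{L^1}+r\,|b|(\R^N)\big).
\]
\end{lemma}

\begin{proof}
We have $\Delta m=\sum\partial_k\partial_lX^{kl}+\dv b$. Taking Fourier transforms, we find
\[
m-G_r*m=\sum_{k,l}\partial_k\partial_l\Delta^{-1}\big(X^{kl}-G_r*X^{kl}\big)-\int_0^{r^2}\dv\,(G_{\sqrt s}*b)\,ds .
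\]
The operators $\partial_k\partial_l\Delta^{-1}$ are of weak type $(1,1)$ by the Calder\'on-Zygmund theorem, and $\|X-G_r*X\|_{L^1}\le2\|X\|_{L^1}$. Since $\|\nabla G_{\sqrt s}\|_{L^1}\le C(N)s^{-1/2}$, the last term has $L^1$ norm at most $C(N)\,r\,|b|(\R^N)$. Chebyshev's inequality completes the proof.
\end{proof}

\end{document}
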